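\documentclass[12pt]{article}

\usepackage{times}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[breaklinks]{hyperref}

\newcommand{\bits}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\rkp}{\mathrm{rk}_{+}}
\newcommand{\rkb}{\mathrm{rk}_{\mathrm{bin}}}
\newcommand{\fool}{\mathrm{fool}}
\newcommand{\zz}{\mathbf{0}}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\begin{document}
\title{Nonnegative rank and partition size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The binary rank of a boolean matrix is the least number of all-ones rectangles needed to partition its ones. It is bounded below by the nonnegative rank, which in turn dominates both the rank and the size of any fooling set. A boolean matrix of nonnegative rank $r$ has binary rank at most $r^{O(\log r)}$. In the other direction, Watson \cite{Watson16} gave matrices whose binary rank is $4/3$ times their nonnegative rank, and to our knowledge it has been open whether the two are polynomially related.

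Here we show that they are not. We construct boolean matrices of nonnegative rank at most $r$ and binary rank $r^{\Omega(\log\log r)}$. These matrices even have a fractional partition into $r$ monochromatic rectangles, so the linear programming relaxation of the partition number has a superpolynomial integrality gap. The construction iterates a function of seven variables built around an odd cycle, and the lower bound is a rank argument in characteristic two.
\end{abstract}

\section{Introduction}
A $1$-rectangle of a boolean matrix $M$ is an all-ones submatrix. The binary rank $\rkb(M)$ is the least number of $1$-rectangles that partition the ones of $M$. The nonnegative rank $\rkp(M)$ is the least number of nonnegative rank-one matrices that sum to $M$. The logarithm of the first is the unambiguous communication complexity of $M$, and the second governs the size of extended formulations \cite{Yannakakis91}. Writing $\fool(M)$ for the largest size of a fooling set and $D(M)$ for deterministic communication complexity, we have
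\[
\max\{\fool(M),\rk(M)\} \le \rkp(M) \le \rkb(M) \le 2^{D(M)} \enspace .
\]
See \cite{Parnas26} for a recent survey of these measures.

Dietzfelbinger et al.\ \cite{DHS96} compared the two bounds on the left and showed $\fool(M)\le \rk(M)^2$. The exponent two was shown to be tight for integer matrices by Hamed and Lee \cite{HamedLee13,FHLT15}, and for boolean matrices by Shigeta and Amano \cite{ShigetaAmano15}. Behind this comparison is the question of how close such lower bounds come to the partitions and protocols they are meant to bound. For two of the three inequalities above, superpolynomial gaps are known. G\"o\"os \cite{Goos15} gave such a gap between rank and nonnegative rank, since widened by Balodis et al.\ \cite{BBGJK21} and Pabbaraju \cite{Pabbaraju26}. G\"o\"os, Pitassi, and Watson \cite{GPW18} gave one between binary rank and $2^{D(M)}$.

Much less is known about the middle inequality. The protocol of Lov\'asz and Saks \cite{LovaszSaks93} shows that $\rkb(M)\le r^{O(\log r)}$ when $\rkp(M)=r$. Watson \cite{Watson16} found an exponential gap for partial matrices. For total matrices he gave an example of nonnegative rank $4$ and binary rank $5$, and a family with a gap of a factor $4/3$. We know of no earlier superpolynomial gap for total matrices.

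We give such a gap. A \emph{fractional partition} of $M$ is a collection of monochromatic rectangles with positive weights such that, at every entry, the rectangles containing that entry have total weight one. If there is one with $r$ rectangles, then $M$ and its complement both have nonnegative rank at most $r$.

\begin{theorem}
\label{thm:main}
There is a constant $c>0$ such that, for infinitely many $r$, some boolean matrix $M$ has a fractional partition with at most $r$ rectangles and satisfies
\[
\rkb(M)\ge r^{c\log\log r} \enspace .
\]
The same lower bound holds for the size of any collection of $1$-rectangles that covers each one of $M$ an odd number of times.
\end{theorem}

Thus unambiguous communication complexity is not $O(\log \rkp(M))$, and no lower bound technique dominated by nonnegative rank determines partition size up to a polynomial. The theorem also separates the partition number from its linear programming relaxation, the zero-error case of the partition bound of Jain and Klauck \cite{JainKlauck10}. Covers behave differently. Their integrality gap is at most logarithmic in the number of entries \cite{KKN95}.

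The gap comes from an odd cycle, which has a fractional perfect matching but no perfect matching. We build a function around such a cycle, so that a partition has to examine one more variable than a fractional partition does. The main difficulty is to make this surplus accumulate when the function is composed with itself. Recursion over a large alphabet with a distinguished blank symbol was used earlier by G\"o\"os \cite{Goos15}. For the lower bound we use the rank method of Razborov \cite{Razborov90}, applied to a lifted polynomial as in the work of Pitassi and Robere \cite{PitassiRobere18} and de Rezende et al.\ \cite{dRMNPRV20}. To handle arbitrary $1$-rectangles we combine this with the blockwise density technique of G\"o\"os et al.\ \cite{GLMWZ16}. All the steps are proved below.

\section{Preliminaries}
We write $\rk_2$ for rank over $\F_2$, and $A|_R$ for the restriction of a matrix $A$ to a rectangle $R$. Logarithms are to base two unless written $\ln$.

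\begin{definition}[Lines and subcubes]
Let $\Sigma$ be a finite alphabet. A \emph{line in direction $i$} in $\Sigma^m$ is obtained by fixing all coordinates but the $i$th, which ranges over all of $\Sigma$. A \emph{subcube of width $d$} in $\bits^n$ is obtained by fixing $d$ coordinates. A set is a \emph{fractional union} of lines, or of subcubes, if its indicator function is a nonnegative linear combination of their indicator functions.
\end{definition}

\begin{fact}[Rank method \cite{Razborov90}]
\label{fact:rank}
Let $A$ be a matrix over $\F_2$ that is zero wherever $M$ is zero, and suppose that $\rk_2(A|_R)\le\rho$ for every $1$-rectangle $R$ of $M$. Then a collection of $1$-rectangles covering each one of $M$ an odd number of times has at least $\rk_2(A)/\rho$ members.
\end{fact}
Indeed, $A$ is the sum over $\F_2$ of its restrictions to the rectangles in the collection, each padded with zeros.

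\begin{fact}[M\"obius inversion]
\label{fact:mobius}
Write the indicator function of $W\subseteq\bits^n$ as a multilinear polynomial over $\F_2$. The coefficient of $\prod_{i\in I}z_i$ is the parity of the number of points of $W$ that are zero outside $I$.
\end{fact}

\section{Construction}
We first define a function $h$ of seven variables and then iterate it. Fix a nonempty finite set $P$ and let $\Sigma=P\cup\{0,1,2,\bot\}$, where the four added symbols are not in $P$. The function $h$ will map $\Sigma^7$ to $P\cup\{\bot\}$. We call a set of inputs \emph{blank-free} if the function under discussion never takes the value $\bot$ on it.

The starting point is the following seven lines in $\Sigma^3$, where $*$ marks the free coordinate:
\[
(*,0,0),\ (1,*,0),\ (*,1,0),\ (2,1,*),\ (*,1,1),\ (0,*,1),\ (0,0,*) \enspace .
\]
Two of these lines meet exactly when they are consecutive in this cyclic order. The seven points of intersection form the set
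\[
B=\{(1,0,0),(1,1,0),(2,1,0),(2,1,1),(0,1,1),(0,0,1),(0,0,0)\} \enspace .
\]
Let $T$ be the set of all other points on the seven lines. Each line contains two points of $B$. Each point of $B$ is on two lines, and each point of $T$ is on one.

Giving every line weight $1/2$ covers $B$ exactly, but covers $T$ only halfway. We use three more coordinates to supply the missing weight. Write $\zz=(0,0)$.

\begin{definition}[The set $G$]
For $w\in\Sigma$ define $E_w\subseteq\Sigma^2$ by
\[
E_w=\begin{cases}
\{\zz\} & w=0\\
\{(a,0): a\ne0\} & w=1\\
\{(0,a): a\ne0\} & \text{otherwise} \enspace .
\end{cases}
\]
Let $G$ be the set of triples $(u,t,w)\in\Sigma^3\times\Sigma^2\times\Sigma$ such that either $u\in B\cup T$ and $t\in E_w$, or $u\in T$ and $t=\zz$.
\end{definition}

For $\sigma\in P$ consider the seven boxes $\{b_1,\sigma\}\times\cdots\times\{b_5,\sigma\}$ with $b\in B\times\{\zz\}$. Let $U_\sigma\subseteq\Sigma^5$ be the set of points lying in an odd number of them. Each box meets each line in zero or two points, so $U_\sigma$ meets each line in an even number of points. The points of $U_\sigma$ in which $\sigma$ does not occur are exactly those of $B\times\{\zz\}$. Put
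\[
D_\sigma=U_\sigma\setminus(B\times\{\zz\}) \enspace .
\]
Every point of $D_\sigma$ contains $\sigma$ and otherwise uses only $0,1,2$, so the sets $D_\sigma$ are pairwise disjoint. Moreover,
\begin{equation}
\label{eq:avoid}
D_\sigma\cap\big((B\cup T)\times\{\zz\}\big)=\emptyset \enspace .
\end{equation}
To see this, let $\ell$ be one of the seven lines. The line $\ell\times\{\zz\}$ contains two points of $B\times\{\zz\}$ and at most one point of $D_\sigma$. It contains an even number of points of $U_\sigma$, so it misses $D_\sigma$.

\begin{definition}[The function $h$]
For $u\in\Sigma^3$, $t\in\Sigma^2$ and $v,w\in\Sigma$ let
\[
h(u,t,v,w)=\begin{cases}
v & (u,t,w)\in G \text{ and } v\in P\\
\sigma & (u,t)\in D_\sigma \text{ and } w=0\\
\bot & \text{otherwise} \enspace .
\end{cases}
\]
\end{definition}
The first two cases do not overlap, by (\ref{eq:avoid}).

\begin{claim}
\label{claim:lines}
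For each $\tau\in P\cup\{\bot\}$, the set $h^{-1}(\tau)$ is a fractional union of lines.
\end{claim}

\begin{proof}
The following lines are contained in $G$:
\begin{enumerate}
\item $\ell\times\{t\}\times\{w\}$, where $\ell$ is one of the seven lines, $w\in\Sigma$ and $t\in E_w$;
\item $\{u\}\times\{\zz\}\times\Sigma$, where $u\in T$;
\item $\{u\}\times(E_w\cup\{\zz\})\times\{w\}$, where $u\in T$ and $w\ne0$.
\end{enumerate}
A point of $G$ with $u\in B$ is on two lines of the first kind. A point with $u\in T$ is on one line each of kinds 1 and 2 if $w=0$, of kinds 2 and 3 if $w\neq0$ and $t=\zz$, and of kinds 1 and 3 otherwise. Giving all these lines weight $1/2$ therefore shows that $G$ is a fractional union of lines.

When $(u,t,w)\in G$ the value of $h$ depends only on $v$, and when $(u,t,w)\notin G$ it does not depend on $v$. Hence $h^{-1}(\tau)$ is a disjoint union of copies of $G$, each with a fixed value of $v$, and of lines in the direction of $v$.
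\end{proof}

Next we describe the sets that obstruct an honest partition. Define subsets of $\Sigma^7$ by
\[
C=B\times\{\zz\}\times\{0\}\times\{0\},\qquad
\Psi_\sigma=U_\sigma\times\{0,\sigma\}\times\{0\},\qquad
\Phi_\sigma=\Psi_\sigma\setminus C \enspace .
\]
Notice that $C\subseteq\Psi_\sigma$, that $C$ does not depend on $\sigma$, and that $h=\bot$ on $C$. No point of $\Psi_\sigma$ has a coordinate equal to $\bot$. Also, $\Psi_\sigma$ meets every line in one of the first six directions in an even number of points.

\begin{claim}
\label{claim:gadget}
For each $\sigma\in P$ the following hold.
\begin{enumerate}
\item[(i)] $\Phi_\sigma$ has odd size and is contained in $h^{-1}(\sigma)$.
\item[(ii)] Every blank-free line contains an even number of points of $\Phi_\sigma$.
\item[(iii)] If $V_1\times\cdots\times V_7$ is blank-free and meets $\Phi_\sigma$, then $\bot\in V_i$ for at most one $i$.
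\end{enumerate}
\end{claim}

\begin{proof}
For (i), $|\Psi_\sigma|$ is even and $|C|=7$. A point $(u,t,v,0)$ of $\Phi_\sigma$ has either $(u,t)\in D_\sigma$, or $(u,t)\in B\times\{\zz\}$ and $v=\sigma$. In both cases $h$ takes the value $\sigma$.

For (ii), a blank-free line misses $C$. If it is in one of the first six directions, it therefore meets $\Phi_\sigma$ and $\Psi_\sigma$ in the same, even, number of points. Now take a blank-free line in the direction of $w$. Then $(u,t,1)$ and $(u,t,2)$ are both in $G$. As $E_1$ and $E_2$ are disjoint, this forces $(u,t)\in T\times\{\zz\}$. By (\ref{eq:avoid}) we have $(u,t)\notin U_\sigma$, so the line misses $\Phi_\sigma$.

For (iii), let $p=(u,t,v,0)\in\Phi_\sigma$ be in the box, and suppose that $\bot\in V_i\cap V_j$ with $i<j$. Let $p^i$, $p^j$ and $p^{ij}$ be the points obtained from $p$ by changing the indicated coordinates to $\bot$. All three are in the box, so $h\neq\bot$ on them.

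A point with $w=0$ and $h\ne\bot$ has at most one coordinate equal to $\bot$. Applying this to $p^{ij}$ shows that $j=7$. A point with $w\neq0$ and $h\ne\bot$ has $v\in P$, so $p^{ij}$ also shows that $i\le5$. Now $p^i$ has $w=0$ and has $\bot$ among its first five coordinates. These five coordinates must then lie on $\ell\times\{\zz\}$ for one of the seven lines $\ell$, and $\ell$ is in direction $i$. So $(u,t)$ lies on the same line, and (\ref{eq:avoid}) gives $(u,t)\in B\times\{\zz\}$. But then $(u,t,\bot)\notin G$ and $h(p^j)=\bot$, a contradiction.
\end{proof}

We now substitute functions of boolean variables into $h$. The next definition records what is carried from one level to the next.

\begin{definition}[Type]
Let $F:\bits^n\to S\cup\{\bot\}$ with $|S|=s$. Say that $F$ has \emph{type $(s,d,K)$} if there are sets $W_\sigma\subseteq F^{-1}(\sigma)$ of odd size, for $\sigma\in S$, such that the following hold.
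\begin{enumerate}
\item[(a)] For each $\tau\in S\cup\{\bot\}$, the set $F^{-1}(\tau)$ is a fractional union of subcubes of width at most $d$.
\item[(b)] If a subcube $Q$ has width less than $d/2$, then the parity of $|Q\cap W_\sigma|$ is the same for all $\sigma\in S$.
\item[(c)] If a blank-free subcube $Q$ has width less than $K$, then $|Q\cap W_\sigma|$ is even for all $\sigma\in S$.
\end{enumerate}
\end{definition}

Condition (c) says that, modulo two, it costs $K$ to certify that $F$ is not blank. Condition (b) says that it costs $d/2$ to learn anything about which symbol $F$ takes. The following claim drives the construction. A fractional partition pays for six of the seven inputs to $h$, while modulo two one must certify six inputs and also learn something about the seventh.

\begin{claim}
\label{claim:step}
If there is a function of type $(s,d,K)$ on $n$ bits, with $s\ge4$ and $K\ge d/2$, then there is a function of type $(s-3,\,6d,\,6K+d/2)$ on $7n$ bits.
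\end{claim}

\begin{proof}
Let $F$ be the given function. Name three of the symbols of $S$ as $0,1,2$, and let $P$ consist of the others, so that $\Sigma=S\cup\{\bot\}$. Define
\[
F'(z^1,\ldots,z^7)=h\big(F(z^1),\ldots,F(z^7)\big),\qquad
W'_\sigma=\bigcup_{p\in\Phi_\sigma}W_{p_1}\times\cdots\times W_{p_7}
\]
for $\sigma\in P$. The union is disjoint. By Claim~\ref{claim:gadget}(i), $W'_\sigma$ has odd size and $F'=\sigma$ on it.

For a subcube $Q=Q_1\times\cdots\times Q_7$ and $a\in S$, let $\varphi_i(a)=|Q_i\cap W_a|\bmod 2$. Then
\begin{equation}
\label{eq:parity}
|Q\cap W'_\sigma|\equiv\sum_{p\in\Phi_\sigma}\ \prod_{i=1}^7\varphi_i(p_i) \pmod 2 \enspace .
\end{equation}
We check the three conditions in turn.

\paragraph{Condition (a).}
By Claim~\ref{claim:lines}, the indicator of each value of $F'$ is a nonnegative combination of products of six indicators of values of $F$, on distinct blocks. Expanding each factor by (a) gives subcubes of width at most $6d$.

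\paragraph{Condition (b).}
If $Q$ has width less than $3d$, then $Q_i$ has width less than $d/2$ for some $i\le6$. By (b), $\varphi_i$ is constant on $S$. Since $\Psi_\sigma$ meets every line in direction $i$ evenly, the sum of $\prod_j\varphi_j(p_j)$ over $p\in\Psi_\sigma$ is even. Hence the sum in (\ref{eq:parity}) has the same parity as the corresponding sum over $C$, which does not depend on $\sigma$.

\paragraph{Condition (c).}
Suppose that $Q$ is blank-free and that the sum in (\ref{eq:parity}) is odd. We show that $Q$ has width at least $6K+d/2$. Let $V_i=F(Q_i)$, so that $V_1\times\cdots\times V_7$ is blank-free for $h$. Some $p\in\Phi_\sigma$ has $\varphi_i(p_i)=1$ for all $i$, and this $p$ lies in the box. By (c), each $Q_i$ with $\bot\notin V_i$ has width at least $K$. By Claim~\ref{claim:gadget}(iii) there is at most one other index. As $K\ge d/2$, it remains to show that if $\bot\in V_i$ then $Q_i$ has width at least $d/2$.

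Suppose not. By (b), $\varphi_i$ is identically $1$ on $S$, and so $V_i=\Sigma$. Group the terms of (\ref{eq:parity}) by lines in direction $i$. The terms from any one line are all equal. If they are nonzero, then the line is contained in the box and is thus blank-free, so by Claim~\ref{claim:gadget}(ii) there is an even number of them. The sum is therefore even, a contradiction.
\end{proof}

\begin{claim}
\label{claim:function}
For $L\ge1$ let
\[
n=2(L+2)7^L,\qquad d=2(L+2)6^L,\qquad K=\Big(\frac12+\frac{L}{12}\Big)d \enspace .
\]
There is a function $f:\bits^n\to\bits$ and a set $W\subseteq f^{-1}(1)$ of odd size with two properties. Both $f^{-1}(0)$ and $f^{-1}(1)$ are fractional unions of subcubes of width at most $d$. Every subcube of width less than $K$ contained in $f^{-1}(1)$ has an even number of points of $W$.
\end{claim}

\begin{proof}
Let $e=L+2$ and $q=2^e$, and identify $\bits^{2e}$ with $\F_q^2$ by an $\F_2$-linear map. Choose $3L+1\le q+1$ distinct one-dimensional $\F_q$-subspaces $H_\sigma$. They meet only at the origin. Let $F$ take the value $\sigma$ on $W_\sigma=H_\sigma\setminus\{0\}$ and the value $\bot$ everywhere else.

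We claim that $F$ has type $(3L+1,2e,e)$. The sets $W_\sigma$ have odd size, and (a) holds because points have width $2e$. As $H_\sigma$ has dimension $e$ over $\F_2$, a subcube $Q$ of width less than $e$ meets it in an even number of points. So $|Q\cap W_\sigma|$ is odd exactly when $Q$ contains the origin. This gives (b), and also (c) because $F(0)=\bot$.

Now apply Claim~\ref{claim:step} $L$ times. Each application increases the ratio of the third parameter to the second by $1/12$, and we end with a function of type $(1,d,K)$ on $n$ bits. Let $f$ be the indicator of its only non-blank symbol.
\end{proof}

Claim~\ref{claim:function} is already a separation in the query model. Since $|W|$ is odd, any partition of $f^{-1}(1)$ into subcubes uses one of width at least $K=\Omega(d\log d)$. To obtain a matrix we compose $f$ with an orthogonality test over $\F_3$, chosen because it has large rank over $\F_2$.

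\begin{definition}[The matrices $M$ and $A$]
Let $f,W,n,d,K$ be as in Claim~\ref{claim:function}, and put $N=3^{6n}$. For $a,b\in\F_3^{6n}$ let $g(a,b)=1$ if $\langle a,b\rangle=0$ and $g(a,b)=0$ otherwise. For $x,y\in(\F_3^{6n})^n$ let $z(x,y)=(g(x_1,y_1),\ldots,g(x_n,y_n))$. Define
\[
M(x,y)=f(z(x,y)),\qquad
A(x,y)=\begin{cases}1 & z(x,y)\in W\\ 0&\text{otherwise} \enspace .\end{cases}
\]
\end{definition}

\begin{claim}
\label{claim:upper}
$M$ has a fractional partition with at most $r=3^{n(6d+1)}$ rectangles.
\end{claim}

\begin{proof}
Let $Q$ be a subcube of width at most $d$. The set of entries with $z(x,y)\in Q$ splits into at most $N^d$ rectangles, according to the values of $x_i$ at the fixed coordinates of $Q$. Do this for every subcube in the fractional unions of Claim~\ref{claim:function}, giving each rectangle the weight of its subcube. There are $3^n$ subcubes in all, and $3^nN^d=r$.
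\end{proof}

\section{Lower bound}
The matrix $A$ is zero wherever $M$ is. To apply Fact~\ref{fact:rank} we show that $A$ has nearly full rank over $\F_2$, and that its rank on any $1$-rectangle of $M$ is much smaller. We will use that $n\ge10$ and $N^{1/6}=3^n$.

\begin{claim}
\label{claim:large}
$\rk_2(A)\ge(N/3)^n$.
\end{claim}

\begin{proof}
Let $\Gamma$ be the $N$-by-$N$ matrix of $g$. Let $\omega\in\F_4$ be a primitive cube root of unity and put $\chi_a(b)=\omega^{\langle a,b\rangle}$. The characters $\chi_a$ are linearly independent over $\F_4$, and row $a$ of $\Gamma$ is $\chi_0+\chi_a+\chi_{-a}$. Taking one row from each pair $\pm a\ne0$ shows that $\rk_2(\Gamma)\ge(N-1)/2$.

Write the indicator of $W$ as $\sum_I c_I\prod_{i\in I}z_i$ over $\F_2$. Then $A=\sum_Ic_IA_I$, where $A_I$ is the tensor product with factor $\Gamma$ in the positions of $I$ and the all-ones matrix $J$ in the other positions. As $|W|$ is odd, Fact~\ref{fact:mobius} gives $c_{[n]}=1$. Let $E$ be a matrix over $\F_2$ whose kernel is spanned by the all-ones vector. Then $EJ=0$, and so $E^{\otimes n}A=(E\Gamma)^{\otimes n}$. Therefore
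\[
\rk_2(A)\ge(\rk_2(\Gamma)-1)^n\ge(N/3)^n \enspace . \qedhere
\]
\end{proof}

\begin{claim}
\label{claim:small}
Every $1$-rectangle $R_0$ of $M$ satisfies $\rk_2(A|_{R_0})\le2^{n+1}N^{n-K/6}$.
\end{claim}

\begin{proof}
Call $(R,S)$ \emph{admissible} if $R$ is a $1$-rectangle of $M$, $S\subseteq[n]$, and $g(x_i,y_i)$ is constant on $R$ for each $i\in S$. Choose an admissible pair maximizing $\rk_2(A|_R)N^{5|S|/6}$, and let $\rho=\rk_2(A|_R)$. Since $(R_0,\emptyset)$ is admissible,
\begin{equation}
\label{eq:max}
\rk_2(A|_{R_0})\le\rho N^{5|S|/6} \enspace .
\end{equation}
We may assume that $\rho>0$, and we bound $\rho$ in three steps.

\paragraph{Step 1: removing popular values.}
Suppose that, for some nonempty $I\subseteq[n]\setminus S$, more than an $N^{-2|I|/3}$ fraction of the current rows share the same value of $x_I=(x_i)_{i\in I}$. Delete those rows. Treat columns in the same way. Starting from $R$, repeat until no deletion is possible or the rectangle is empty, and call what remains $R'$.

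A deletion with $|I|=j$ removes a rectangle on which $x_I$ or $y_I$ is fixed. This rectangle splits into at most $2^j$ rectangles on which $g(x_i,y_i)$ is constant for all $i\in S\cup I$. By maximality, $A$ has rank at most $\rho N^{-5j/6}$ on each of them.

Such a deletion multiplies the number of rows or of columns by less than $1-N^{-2j/3}$. There are at most $N^n$ of each to begin with, so the number of deletions with $|I|=j$ is at most
\[
2\big(1+N^{2j/3}n\ln N\big)\le4N^{2j/3}n\ln N \enspace .
\]
The ranks of $A$ on all the removed rectangles thus sum to at most
\[
4\rho n\ln N\sum_{j\ge1}\big(2N^{-1/6}\big)^j\le\frac{96\ln 3\cdot n^2}{3^n}\,\rho\le\frac{\rho}{2} \enspace .
\]
Hence $\rk_2(A|_{R'})\ge\rho/2$. In particular, $R'$ is not empty.

\paragraph{Step 2: $R'$ fills a subcube.}
Choose $(x,y)$ uniformly from $R'$, and let $\zeta=e^{2\pi\sqrt{-1}/3}$. Let $\lambda\in\F_3^{[n]\setminus S}$ have nonempty support $I$. No deletion applies to $R'$, so the distributions of $x_I$ and $y_I$ each have Euclidean norm at most $N^{-|I|/3}$. The matrix with entries $\zeta^{\sum_{i\in I}\lambda_i\langle x_i,y_i\rangle}$, indexed by all values of $x_I$ and $y_I$, has orthogonal rows and spectral norm $N^{|I|/2}$. As $x$ and $y$ are independent,
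\[
\Big|\mathbb{E}\,\zeta^{\sum_i\lambda_i\langle x_i,y_i\rangle}\Big|\le N^{|I|/2}N^{-2|I|/3}=3^{-n|I|} \enspace .
\]
The sum of these bounds over all $\lambda\ne0$ is at most $(1+2\cdot3^{-n})^n-1<1$. By Fourier inversion, $(\langle x_i,y_i\rangle)_{i\notin S}$ takes every possible value with positive probability. Thus $z(x,y)$ ranges over a whole subcube $Q$ whose fixed coordinates are $S$. As $R'$ is a $1$-rectangle, $Q\subseteq f^{-1}(1)$.

\paragraph{Step 3: the degree drops on $Q$.}
Write the indicator of $W$, restricted to $Q$, as a multilinear polynomial over $\F_2$ in the variables outside $S$. By Fact~\ref{fact:mobius}, the coefficient of $\prod_{i\in I}z_i$ is the parity of the number of points of $W$ in a subcube of $Q$ that has width $n-|I|$ in $\bits^n$. By Claim~\ref{claim:function}, this is zero when $n-|I|<K$. So the polynomial has degree at most $n-m$, where $m=\max\{K,|S|\}$.

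The monomial indexed by $I$ gives a matrix of rank at most $N^{|I|}$, and there are at most $2^n$ monomials. Hence $\rho/2\le\rk_2(A|_{R'})\le2^nN^{n-m}$. Substituting into (\ref{eq:max}),
\[
\rk_2(A|_{R_0})\le2^{n+1}N^{n-m+5|S|/6}\le2^{n+1}N^{n-K/6} \enspace . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Claim~\ref{claim:upper}, $M$ has a fractional partition with at most $r=3^{n(6d+1)}$ rectangles. By Fact~\ref{fact:rank} and Claims~\ref{claim:large} and~\ref{claim:small}, a collection of $1$-rectangles covering each one of $M$ an odd number of times has size at least
\[
\frac{(N/3)^n}{2^{n+1}N^{n-K/6}}=\frac{3^{nK}}{2\cdot6^n}\ge3^{n(K-2)}\ge r^{L/84} \enspace .
\]
The last step uses $K-2\ge Ld/12$ and $6d+1\le7d$. A partition of the ones is such a collection. Finally, $nd=4(L+2)^2\,42^L$, so $\log\log r\le6L$ for all large $L$. The theorem follows with $c=1/504$.
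\end{proof}

The characteristic matters in this proof. Over any field, the rank method includes the rank bound (take $A=M$) and the fooling set bound (take $A$ supported on the fooling set). Over the reals it cannot exceed $\rkp(M)$. If $M=\sum_{k=1}^rM_k$ with each $M_k$ nonnegative and of rank one, then $A=\sum_kA\circ M_k$, where $\circ$ is the Hadamard product, and $A\circ M_k$ has the same rank as the restriction of $A$ to the $1$-rectangle supporting $M_k$. The weights in our fractional partition have powers of two as denominators. The same argument therefore shows that, for our matrices, the method gives at most $r$ over every field of characteristic other than two.

\section{Conclusion}
We have constructed boolean matrices of nonnegative rank at most $r$ and binary rank $r^{\Omega(\log\log r)}$. Binary rank is thus not polynomially related to nonnegative rank, nor the partition number to its linear programming relaxation.

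Our bound does not reach the upper bound $r^{O(\log r)}$, and it does not improve the known quadratic separation between $D(M)$ and $\log\rk(M)$. Each level of the recursion multiplies $d$ by a constant but only adds a constant to $K/d$, which is why we obtain $\log\log r$ in the exponent. The query version of the remaining problem may be the place to start. If $f^{-1}(1)$ is a fractional union of subcubes of width $d$, can every partition of it into subcubes require width $d^{1+\epsilon}$ for some fixed $\epsilon>0$?

\end{document}
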